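\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\advance\hoffset-20mm \advance\textwidth40mm

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sit}[thm]{}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tY}{\widetilde Y}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\SAff}{SAff}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Infinite transitivity, strong approximation, and expanders}
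\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the strong approximation theorem for linear groups to nonlinear groups of automorphisms. Let $\Gamma$ be generated by finitely many unipotent automorphisms of an affine variety over $\QQ$, and let $Y$ be the orbit of a rational point under the corresponding one-parameter groups. We show that, modulo any integer without small prime factors, the $\Gamma$-orbits on $Y$ are classified by the Frobenius classes in the finite group $\pi_1(Y)$. The same holds for groups generated by Zariski dense subgroups of perfect simply connected algebraic groups. In that case the orbits modulo square-free integers are expanders, with a constant independent of the variety. Consequently, any flexible variety over $\overline\QQ$ carries a finitely generated group of automorphisms which, modulo almost every prime, has a bounded number of orbits and induces the full alternating group on each of them.
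\end{abstract}
\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}
Let $X$ be an affine variety of dimension at least $2$ over an algebraically closed field of characteristic zero, and let $\SAut(X)$ be the group generated by all $\GG_a$-actions on $X$. One calls $X$ \emph{generically flexible} if this group has an open orbit $Y$. Its action on $Y$ is then \emph{infinitely transitive} (\cite[Thm.~2.2]{AFKKZ}): for each $m$ it is transitive on the variety $Y^{(m)}$ of ordered $m$-tuples of distinct points.

Arzhantsev, Kuyumzhiyan, and Zaidenberg asked how small a group with this property can be. They conjectured that finitely many $\GG_a$-subgroups always suffice, and proved this for nondegenerate toric varieties smooth in codimension two (\cite[Conj.~1.1 and Thm.~1.3]{AKZ}); see \cite{AA,Arz} for later work. The groups so obtained are still not finitely generated as abstract groups. There is a reason for this. A finitely generated group of automorphisms preserves congruences between points, and so is never $2$-transitive on an infinite orbit, see Lemma~\ref{lem:obstruction}. For such groups the question of transitivity is an arithmetic one: what are their orbits modulo an ideal?

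For linear groups the answer is classical. By the strong approximation theorem of Matthews--Vaserstein--Weisfeiler and Nori (\cite{MVW,Nor}), a Zariski dense subgroup of a simply connected semisimple $\QQ$-group maps onto its congruence quotients away from finitely many primes. By the theorem of Salehi Golsefidy and Varj\'u (\cite{SGV}), the Cayley graphs of the square-free quotients are expanders. The nonlinear results known to us concern particular groups. For the Markoff surface see \cite{BGS,Che}. The closest to our subject is the work of Caprace and Kassabov \cite{CK}, who constructed explicit tame subgroups of $\Aut(\A^n)$, $n\ge3$, with property (T) and with alternating congruence quotients. The aim of the present paper is to prove theorems of this type on arbitrary varieties, with no assumption on the shape of the generators.

Let $k$ be a number field. We call a pair $(H,\Delta)$ \emph{admissible} if
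\begin{itemize}
\item[(i)] $H$ is either $\GG_a$, or a connected, perfect, simply connected linear algebraic $k$-group;
\item[(ii)] $\Delta\subset H(k)$ is finitely generated and Zariski dense in the Weil restriction $R_{k/\QQ}H$.
\end{itemize}
Take admissible pairs $(H_1,\Gamma_1),\ldots,(H_r,\Gamma_r)$ and let the $H_i$ act on an affine $k$-variety $X$ in any way. Consider the transformation groups
\[G=\langle H_1(\bar k),\ldots,H_r(\bar k)\rangle\quad\mbox{and}\quad\Gamma=\langle\Gamma_1,\ldots,\Gamma_r\rangle\,.\]
As a rule, $G$ is infinite dimensional. For $k=\QQ$, any group generated by finitely many unipotent automorphisms is such a $\Gamma$. Below $\cO$ stands for $\cO_k[1/N]$, where $N$ is sufficiently divisible, and varieties are identified with their models over $\cO$. Our main result is the following (see Theorem~\ref{thm:SA}).

\begin{thm}\label{thm:main-1}
Let $Y=G.x$ where $x\in X(k)$. The universal cover $\tY\to Y$ is a torsor under a finite $k$-group, and one can choose $N$ so that the following holds for any nonzero ideal $\fa\subset\cO$. Two points of $Y(\cO/\fa)$ lie in the same $\Gamma$-orbit if and only if the fibers of $\tY$ over them are isomorphic torsors. In particular, if $Y_{\bar k}$ is simply connected, then $\Gamma.x$ is dense in $\prod_{\fp\nmid N}Y(\cO_\fp)$.
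\end{thm}

Fix finite symmetric generating sets $\Sigma_i\subset\Gamma_i$, and let $\Sigma$ be their union. A finite $\Gamma$-set $\Omega$ is an \emph{$\varepsilon$-expander} if $\max_{s\in\Sigma}\|sf-f\|\ge\varepsilon\|f\|$ for any $f$ in the space $\ell^2_0(\Omega)$ of functions with zero mean. We establish the following fact, see Theorem~\ref{thm:exp}.

\begin{thm}\label{thm:main-2}
Suppose that all the $H_i$ are perfect. Then, for a suitable $N$, every $\Gamma$-orbit in $Y(\cO/\fa)$ with $\fa$ square-free is an $\varepsilon$-expander. The constant $\varepsilon>0$ depends only on the $H_i$ and the $\Sigma_i$, and not on the variety or on the actions.
\end{thm}

Applied to configuration spaces, these theorems give an arithmetic form of infinite transitivity, see Section~\ref{ss:flexible}.

\begin{thm}\label{thm:main-3}
Let $X$ be a generically flexible affine variety over $\overline\QQ$ of dimension at least $2$, with open orbit $Y$. There is a finitely generated subgroup $\Gamma\subset\SAut(X)$, defined along with $X$ over a number field $k$, with the following properties.
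\begin{itemize}
\item[\rm(a)] For almost all primes $\fp$, the $\Gamma$-orbits in $Y(\cO/\fp)$ correspond bijectively to the conjugacy classes of $\pi_1(Y)$, and $\Gamma$ induces the alternating group on each orbit.
\item[\rm(b)] If $Y$ is simply connected, then for any $m$ the $\Gamma$-orbit of any point of $Y^{(m)}(k)$ is dense in $\prod_{\fp\nmid N}Y^{(m)}(\cO_\fp)$ for some $N$, and is not a thin set.
\item[\rm(c)] If $X$ admits a nontrivial $\SL_2$-action, one can choose $\Gamma$ and $\varepsilon>0$ so that, in addition, for any $m$ and almost all $\fp$ the $\Gamma$-orbits in $Y^{(m)}(\cO/\fp)$ are $\varepsilon$-expanders.
\end{itemize}
\end{thm}

By (b), the integral points of $Y$ have the Hilbert property. This is the behavior that Corvaja and Zannier expect of simply connected varieties with dense integral points, see \cite{CZ,Coc}. For the affine spaces we go further. If $n\ge3$, an explicit finitely generated group satisfies an exact local-global principle on tuples of points of $\ZZ^n$, see Theorem~\ref{thm:local-global}.

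The geometric input is obtained in Section~\ref{sec:words}. On a simply connected orbit, the long words which send one given point to another contain a smooth irreducible family of the expected dimension. In Section~\ref{sec:finite} we count the points of these families over finite rings, and in Section~\ref{sec:SA} we combine the result with the linear theorems for the individual $H_i$. Several ideas come from elsewhere. Reduction of products of unipotent groups modulo $p$ is the method of Nori \cite{Nor} and Hrushovski--Pillay \cite{HP} in the linear case. Stabilizing a Stein factorization along chains is in the spirit of Koll\'ar \cite{Kol}. Deducing a spectral gap from the angles between spaces of invariant vectors goes back to \cite{DJ,EJ}, and the passage from $4$-transitivity to alternating groups is as in \cite{CK}.

\section{Words and the fundamental group of an orbit}\label{sec:words}

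Fundamental groups are \'etale and geometric. We use freely that in characteristic zero a product of simply connected varieties is simply connected, and that removing a closed subset of codimension at least $2$ from a smooth variety does not change $\pi_1$.

\begin{sit}\label{sit:setup}
Let $H_1,\ldots,H_r$ be as in (i); they are simply connected varieties. Let them act on a smooth, geometrically irreducible, quasi-projective $k$-variety $Y$ of dimension $n$. Suppose that $G=\langle H_1(\bar k),\ldots,H_r(\bar k)\rangle$ is transitive on $Y(\bar k)$. The orbit in Theorem~\ref{thm:main-1} is such a variety, since it is Galois stable and locally closed (\cite[Prop.~1.3]{AFKKZ}).
\end{sit}

\begin{nota}
A \emph{word} is a finite sequence $w=(i_1,\ldots,i_s)$ in $\{1,\ldots,r\}$. We let $H_w=H_{i_1}\times\cdots\times H_{i_s}$, and for $h\in H_w$ we write $h.y=h_s\cdots h_1.y$. Consider the morphism
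\[\Phi_w\colon H_w\times Y\to Y\times Y,\quad (h,y)\mapsto(y,h.y)\,.\]
We call $w$ \emph{full} if $\Phi_w$ is surjective. Full words exist by \cite[Prop.~1.5]{AFKKZ}. We say that $w'$ \emph{contains} $w$ if $w$ is obtained from $w'$ by deleting letters. Then $H_w$ embeds in $H_{w'}$, the missing coordinates being set to $1$. Finally, we let
\[v=(1,2,\ldots,r,r,\ldots,2,1)\,.\]
Every word is contained in a power $v^j$.
\end{nota}

The finiteness in the next lemma is known for flexible varieties, and more generally for subelliptic ones (\cite{Kus}).

\begin{lem}\label{lem:cover}
\begin{itemize}
\item[\rm(a)] The group $\pi_1(Y)$ is finite. If $Y(k)\ne\emptyset$, then there is a torsor $\tY\to Y$ under a finite $k$-group $\Pi$ such that $\tY_{\bar k}$ is connected and simply connected.
\item[\rm(b)] For any such torsor the actions of the $H_i$ lift to $\tY$, commute with $\Pi$, and satisfy the assumptions of {\rm\ref{sit:setup}}.
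\end{itemize}
\end{lem}

\begin{proof}
(a) Let $w$ be full and $y\in Y(\bar k)$. Since $H_w$ is simply connected, the surjection $H_w\to Y$, $h\mapsto h.y$, lifts to any connected finite \'etale cover $Y'$ of $Y_{\bar k}$, and the lift is dominant. So $\bar k(Y')$ embeds in the algebraic closure of $\bar k(Y)$ in $\bar k(H_w)$. This bounds the degree of $Y'$.

A rational point splits the projection of the arithmetic fundamental group onto ${\rm Gal}(\bar k/k)$. The image of the splitting has finite index and defines a $k$-model $\tY$ of the universal cover. One takes for $\Pi$ the group scheme of deck transformations.

(b) Over $\bar k$ the morphism $H_i\times\tY\to Y$ has a unique lift to $\tY$ which is the identity on $\{1\}\times\tY$. By uniqueness of lifts, it is defined over $k$, is an action, and commutes with $\Pi$. For $z\in\tY(\bar k)$ the constructible set $H_w.z$ maps onto $Y$, hence contains a dense open subset of $\tY$. Any two such sets meet, and so there is only one orbit.
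\end{proof}

\begin{lem}\label{lem:generic}
If $Y_{\bar k}$ is simply connected, then for $j\gg1$ the word $v^j$ is full and the generic fiber of $\Phi_{v^j}$ is geometrically irreducible.
\end{lem}

\begin{proof}
We work over $\bar k$. For a full word $w$ let $K_w$ be the algebraic closure of $\bar k(Y\times Y)$ in $\bar k(H_w\times Y)$. Let $\pi_w\colon Z_w\to Y\times Y$ be the normalization in $K_w$, and let $d(w)=\deg\pi_w$. Since $H_w\times Y$ is normal, $\Phi_w$ factors through a morphism $\psi_w\colon H_w\times Y\to Z_w$.

Let $w'$ contain $w$. The restriction of $\psi_{w'}$ to $H_w\times Y$ is dominant, because $\Phi_w$ is dominant and $\pi_{w'}$ is finite. Hence $K_{w'}$ embeds in $K_w$, and $d(w')\le d(w)$. Choose a full word $w$ with $d(w)$ minimal. It suffices to show that $d(w)=1$.

Let $w'=(w,i)$ and $h\in H_i$. The restriction of $\psi_{w'}$ to $H_w\times\{h\}\times Y$ covers $({\rm id}\times h)\circ\Phi_w$. As before it gives an embedding of $K_{w'}$ in $K_w$, which is onto by the minimality of $d(w)$. Thus the finite cover $({\rm id}\times h)\circ\pi_w$ is isomorphic to $\pi_{w'}$, whatever $h$ is. It follows that the branch locus of $\pi_w$ is invariant under $H_i$ acting on the second factor. In the same way, the word $(i,w)$ shows that $(h^{-1}\times{\rm id})\circ\pi_w$ is independent of $h$ up to isomorphism. So the branch locus is a proper closed $(G\times G)$-invariant subset of $Y\times Y$, hence is empty. Therefore $Z_w$ is a connected \'etale cover of the simply connected variety $Y\times Y$, and $d(w)=1$.
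\end{proof}

The following proposition is the main result of this section.

\begin{prop}\label{prop:U}
Suppose that $Y_{\bar k}$ is simply connected and that a finite $k$-group $\Pi$ acts on $Y$ commuting with the $H_i$. Then for some power $w=v^l$ there is a $\Pi$-invariant open $k$-subvariety $U\subset H_w\times Y$ such that $\Phi_w\colon U\to Y\times Y$ is smooth and surjective, with all fibers geometrically irreducible.
\end{prop}

\begin{proof}
Let $u=v^j$ be as in Lemma~\ref{lem:generic}. Over a dense open $k$-subvariety $V\subset Y\times Y$ the morphism $\Phi_u$ is smooth with geometrically irreducible fibers. Shrinking $V$ we make it invariant under the diagonal action of $\Pi$. Put $w=u^3$ and
\begin{align*}
U&=\{(a,b,c,y)\in H_u^3\times Y\mid (a.y,\,b.a.y)\in V\}\,,\\
B&=\{(a,c,y,y')\in H_u^2\times Y^2\mid (a.y,\,c^{-1}.y')\in V\}\,,
\end{align*}
where $c^{-1}$ is the inverse of the automorphism defined by $c$. The restriction of $\Phi_w$ factors as
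\[U\to B\to Y\times Y,\qquad (a,b,c,y)\mapsto(a,c,y,\,c.b.a.y)\mapsto(y,\,c.b.a.y)\,.\]
The first arrow is the base change of $\Phi_u$ by the morphism $B\to V$, $(a,c,y,y')\mapsto(a.y,c^{-1}.y')$. The second is smooth, and its fibers are open in $H_u^2$. They are nonempty because $u$ is full and is a palindrome. So both arrows are smooth surjections with geometrically irreducible fibers. Since smooth morphisms are open, the same holds for their composition.
\end{proof}

\section{Orbits over finite rings}\label{sec:finite}

\begin{sit}\label{sit:models}
Let $Y$ be as in \ref{sit:setup}, and let $\tY\to Y$ be a $\Pi$-torsor as in Lemma~\ref{lem:cover}. Apply Proposition~\ref{prop:U} to $\tY$ to get $w=v^l$ and $U\subset H_w\times\tY$. For a suitable $N$ all these data extend over $\cO=\cO_k[1/N]$ in such a way that
\begin{itemize}
\item the $H_i$, $Y$, and $\tY$ are smooth and separated over $\cO$ with geometrically irreducible fibers;
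\item $\tY\to Y$ is a torsor under a finite \'etale group scheme $\Pi$ which commutes with the $H_i$ and preserves $U$;
\item $U\to\tY\times\tY$ is a smooth surjection with geometrically irreducible fibers.
\end{itemize}

By a \emph{finite $\cO$-algebra} $R$ we mean one of finite cardinality. We let $G(R)$ be the transformation group generated by the $H_i(R)$. For a $\Pi$-torsor $\tau$ over $R$, we let $Y(R)_\tau$ be the set of those $y\in Y(R)$ for which the fiber $\tY_y$ is isomorphic to $\tau$.

Given a finite set on which the $H_i(R)$ act, let $P_i$ be the operator of averaging over $H_i(R)$. It is the orthogonal projection onto the $H_i(R)$-invariant functions. We put $A=P_r\cdots P_1$.
\end{sit}

\begin{sit}\label{sit:LW}
We use the Lang--Weil estimate (\cite{LW}) in the following form. Given a separated morphism of schemes of finite type over $\cO$, there is a constant $C$ with this property. If an $\FF_q$-variety $F$ becomes isomorphic over $\overline\FF_q$ to an irreducible geometric fiber of dimension $d$, then
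\[\bigl|\,|F(\FF_q)|-q^d\,\bigr|\le Cq^{d-1/2}\,.\]
Indeed, the Betti numbers with compact support of the geometric fibers are bounded, and one applies the trace formula and the weight bounds of \cite{Del}.
\end{sit}

\begin{thm}\label{thm:finite}
One can choose $N$ so that for any finite $\cO$-algebra $R$ and any $\Pi$-torsor $\tau$ over $R$ the following hold.
\begin{itemize}
\item[\rm(a)] The set $Y(R)_\tau$ is nonempty and is a single $G(R)$-orbit.
\item[\rm(b)] The norm of $A$ on $\ell^2_0(Y(R)_\tau)$ is at most $1/2$.
\item[\rm(c)] If $R=\FF_q$, then $|Y(R)_\tau|\ge q^n/(2|\pi_1(Y)|)$.
\end{itemize}
\end{thm}

\begin{proof}
Let $T\to Y_R$ be the twist of $\tY_R$ by $\tau$. Its points are the pairs consisting of a point $y$ of $Y$ and an isomorphism $\tau\cong\tY_y$. So the image of $T(R)$ in $Y(R)$ is $Y(R)_\tau$. Locally in the \'etale topology of $R$ the scheme $T$ is isomorphic to $\tY_R$, with transition maps in $\Pi$. Hence the $H_i$ act on $T$, and $U$ gives rise to an open subscheme $U'\subset H_w\times T$. It is smooth over $T\times T$ and has the same geometric fibers as $U$.

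Suppose first that $R$ is local, with maximal ideal $\mathfrak m$ and residue field $\FF_q$. Enlarging $N$ we may assume that $q$ exceeds any given constant. Then $|T(\FF_q)|\ge q^n/2$ by \ref{sit:LW}, which proves (c). For a smooth $R$-scheme $F$ of relative dimension $d$ one has $|F(R)|=|\mathfrak m|^d\,|F(\FF_q)|$. Put $D=\dim H_w$. The fiber $U'_{z,z'}$ over a point $(z,z')\in T(R)^2$ has relative dimension $D-n$. So the powers of $|\mathfrak m|$ cancel, and \ref{sit:LW} gives
\begin{equation}\label{eq:count}
\frac{|U'_{z,z'}(R)|}{|H_w(R)|}\ge\frac{1-\delta}{|T(R)|}\quad\mbox{where}\quad\delta=C'q^{-1/2}\,.
\end{equation}
The constant $C'$ does not depend on $R$, $\tau$, $z$, or $z'$. We may assume that $\delta\le4^{-l}$.

Since $w=v^l$, the operator $M=(A^*A)^l$ on $\ell^2(T(R))$ is given by
\[(Mf)(z)=\frac1{|H_w(R)|}\sum_{h\in H_w(R)}f(h.z)\,.\]
Its matrix is symmetric and stochastic, and its $(z,z')$-entry is at least the left hand side of \eqref{eq:count}. Let $J$ be the orthogonal projection onto the constants. The matrix $M-(1-\delta)J$ has nonnegative entries, and its row and column sums equal $\delta$. So its norm is at most $\delta$. On $\ell^2_0(T(R))$ this gives $\|A\|^{2l}=\|M\|\le\delta$, that is, $\|A\|\le1/2$.

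In general $R$ is a product of local rings $R_s$. Then $T(R)=\prod_sT(R_s)$, and $A$ is the tensor product of the corresponding operators $A_s$. Each $A_s$ fixes the constants and preserves $\ell^2_0(T(R_s))$. The space $\ell^2_0(T(R))$ is the orthogonal sum of those tensor products of these two subspaces which have at least one factor of type $\ell^2_0$. Hence $\|A\|\le1/2$ on $\ell^2_0(T(R))$ in this case too.

In particular, every $G(R)$-invariant function on $T(R)$ is constant. So $G(R)$ is transitive on the nonempty set $T(R)$, and (a) follows. The equivariant surjection $T(R)\to Y(R)_\tau$ then has fibers of equal size. Therefore the pullback embeds $\ell^2_0(Y(R)_\tau)$ in $\ell^2_0(T(R))$, multiplies norms by a constant, and commutes with $A$. This proves (b).
\end{proof}

\section{Strong approximation and expanders}\label{sec:SA}

\begin{sit}\label{sit:linear}
Let the pairs $(H_i,\Gamma_i)$ be admissible. For $N$ sufficiently divisible one has $\Gamma_i\subset H_i(\cO)$, and the following hold.
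\begin{itemize}
\item[(SA)] For any nonzero ideal $\fa\subset\cO$ the map $\Gamma_i\to H_i(\cO/\fa)$ is onto.
\item[(E)] If $H_i$ is perfect, there is $\kappa_i>0$ such that for any square-free $\fa$ and any vector $f$ in a unitary representation of $H_i(\cO/\fa)$ one has
\[\max_{s\in\Sigma_i}\|sf-f\|\ge\kappa_i\|f-P_if\|\,.\]
\end{itemize}
For $H_i=\GG_a$, (SA) holds because $\Gamma_i$ contains a subgroup of finite index in $\cO_k$. For a perfect $H_i$ one applies two theorems to $R_{k/\QQ}H_i$. The first says that a finitely generated Zariski dense subgroup of a connected, perfect, simply connected $\QQ$-group $H$ has open closure in $\prod_{p\nmid N}H(\ZZ_p)$ (\cite[Thm.~5.4]{Nor}, see also \cite[Thm.~A]{SGV}). The second says that the Cayley graphs of its reductions modulo the square-free integers prime to $N$ form a family of expanders (\cite[Thm.~1]{SGV}). Property (E) is the spectral form of the latter statement.
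\end{sit}

\begin{thm}\label{thm:SA}
Let $\tY\to Y$ be as in {\rm\ref{sit:models}}. For a suitable $N$ and any nonzero ideal $\fa\subset\cO$, the map $y\mapsto\tY_y$ induces a bijection
\[\Gamma\backslash Y(\cO/\fa)\longrightarrow H^1(\cO/\fa,\Pi)\,.\]
If $Y_{\bar k}$ is simply connected and $x\in Y(\cO)$, then $\Gamma.x$ is dense in $\prod_{\fp\nmid N}Y(\cO_\fp)$.
\end{thm}

\begin{proof}
By (SA) the groups $\Gamma$ and $G(\cO/\fa)$ induce the same permutations of $Y(\cO/\fa)$. So the first assertion is Theorem~\ref{thm:finite}(a). If $\Pi$ is trivial, it says that $\Gamma.x$ maps onto $Y(\cO/\fa)$ for every $\fa$, which is the second assertion.
\end{proof}

Together with Lemma~\ref{lem:cover} this proves Theorem~\ref{thm:main-1}.

\begin{cor}\label{cor:thin}
If $Y_{\bar k}$ is simply connected, $n\ge1$, and $x\in Y(k)$, then $\Gamma.x$ is not a thin subset of $Y(k)$.
\end{cor}

\begin{proof}
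A thin set is contained in $Z(k)\cup\bigcup_{j=1}^t\varphi_j(W_j(k))$. Here $Z\subsetneq Y$ is closed, the $W_j$ are geometrically irreducible, and the $\varphi_j\colon W_j\to Y\setminus Z$ are finite of degree at least $2$. We may suppose that $t\ge1$, that the $\varphi_j$ extend to finite morphisms over $\cO$, and that $x\in Y(\cO)$. By \cite[Thm.~3.6.2]{Ser}, for each $j$ there are infinitely many $\fp$ such that some point of $(Y\setminus Z)(\cO/\fp)$ does not lift to $W_j(\cO/\fp)$. Choose such points at distinct primes $\fp_1,\ldots,\fp_t$. By Theorem~\ref{thm:SA} they are the reductions of one point of $\Gamma.x$. This point is not in $Z$. It does not lift to $W_j(k)$, because a lift would be integral at $\fp_j$.
\end{proof}

\begin{thm}\label{thm:exp}
Suppose that all the $H_i$ are perfect, and let $\varepsilon=\min_i\kappa_i/(2r)$. For any $\tY\to Y$ as in {\rm\ref{sit:models}} there is $N$ such that every $\Gamma$-orbit in $Y(\cO/\fa)$ with $\fa$ square-free is an $\varepsilon$-expander.
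\end{thm}

\begin{proof}
By Theorem~\ref{thm:SA} such an orbit has the form $Y(R)_\tau$, where $R=\cO/\fa$. Let $f\in\ell^2_0(Y(R)_\tau)$. Theorem~\ref{thm:finite}(b) and the bounds $\|P_i\|\le1$ yield
\[\tfrac12\|f\|\le\|f-P_r\cdots P_1f\|\le\sum_{i=1}^r\|f-P_if\|\,.\]
So $\|f-P_if\|\ge\|f\|/(2r)$ for some $i$. It remains to apply (E).
\end{proof}

This proves Theorem~\ref{thm:main-2}.

\begin{rem}
The restriction to square-free ideals comes only from (E). For instance, if $k=\QQ$ and the $\Gamma_i$ are Zariski dense subgroups of $\SL_{d_i}(\ZZ)$, then (E) holds for all moduli (\cite{BV}). In this case Theorem~\ref{thm:exp} holds for all nonzero $\fa\subset\cO$.
\end{rem}

\section{Infinite transitivity and finitely generated groups}

We start with the obstruction mentioned in the Introduction. It is probably well known.

\begin{lem}\label{lem:obstruction}
A finitely generated group of automorphisms of an affine variety $X\subset\A^s$ cannot act $2$-transitively on an infinite orbit.
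\end{lem}

\begin{proof}
Write the generators and their inverses as polynomial maps. Their coefficients and the coordinates of one point of the orbit generate a domain $B$ of finite type over $\ZZ$, and the orbit lies in $B^s$. The ideal $I(x,y)\subset B$ generated by the coordinates of $x-y$ is invariant under the diagonal action. If the action is $2$-transitive, it is the same nonzero ideal $I$ for all $x\ne y$. Take a maximal ideal $\mathfrak m\not\supset I$. Then the orbit injects into the finite set $(B/\mathfrak m)^s$.
\end{proof}

\subsection{Flexible varieties}\label{ss:flexible}
The next proposition depends on the classification of finite simple groups through the following consequence. A $4$-transitive permutation group on a finite set with at least $25$ elements contains the alternating group (\cite[Thm.~4.11]{Cam}).

\begin{prop}\label{prop:alt}
Let $\tY\to Y$ be as in {\rm\ref{sit:models}}. Suppose that $n\ge2$ and that $G$ is $4$-transitive on $Y(\bar k)$.
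\begin{itemize}
\item[\rm(a)] For a suitable $N$ and any finite field $F$ which is an $\cO$-algebra, the group induced by $G(F)$ on each orbit $Y(F)_\tau$ contains the alternating group.
\item[\rm(b)] The variety $Y^{(m)}$ satisfies the assumptions of {\rm\ref{sit:models}} for every $m$, with the group $\Pi^m$ in place of $\Pi$.
\end{itemize}
\end{prop}

\begin{proof}
The preimage of $Y^{(m)}$ in $\tY^m$ is a $\Pi^m$-torsor over $Y^{(m)}$. Its complement has codimension at least $2$, so it is geometrically connected and simply connected. Thus (b) only asserts that $G$ is transitive on $Y^{(m)}(\bar k)$.

(a) Apply Theorem~\ref{thm:finite}(a) to $Y^{(4)}$. The fibers over all quadruples of distinct points of $Y(F)_\tau$ are isomorphic to $\tau^4$. Hence $G(F)$ is $4$-transitive on $Y(F)_\tau$. By Theorem~\ref{thm:finite}(c) we may assume that this set has at least $25$ elements.

(b) Let $y\in Y^{(m)}(k')$, where $k'$ is a finite extension of $k$. Choose a prime of $k'$ not dividing $N$, with local ring $\cO'$, such that $y\in Y^{(m)}(\cO')$. Let $\bar y\in Y^{(m)}(\overline\FF_p)$ be the reduction of $y$. Any finite subset of $Y(\overline\FF_p)$ lifts to $\tY(F)$ for arbitrarily large finite fields $F$. It then lies in the orbit $Y(F)_\tau$ with $\tau$ trivial, and we may assume that this orbit has at least $m+2$ elements. So by (a) the sets $H_{v^j}(\overline\FF_p).\bar y$, $j\ge1$, cover $Y^{(m)}(\overline\FF_p)$. Their closures form an increasing chain of irreducible subsets, which must stabilize. Hence for some $j$ the $\cO'$-morphism
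\[H_{v^j}\to Y^{(m)},\quad h\mapsto h.y\,,\]
is dominant on the special fiber. At some point its fiber dimension therefore equals $\dim H_{v^j}-mn$. By upper semicontinuity it is at most this number in a neighborhood of that point. The neighborhood meets the generic fiber, so the morphism is dominant over $k'$ as well. Thus every $G$-orbit in $Y^{(m)}(\bar k)$ contains a dense open subset, and there is only one orbit.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main-3}}]
If $X$ has no nontrivial $\SL_2$-action, let $\mathfrak F$ be the family of all $\GG_a$-actions on $X$. Otherwise let $\mathfrak F$ be the family of all $\SL_2$-actions. In both cases $\mathfrak F$ generates a nontrivial normal subgroup of $\SAut(X)$. A nontrivial normal subgroup of an infinitely transitive permutation group is infinitely transitive (\cite[Cor.~7.2A]{DM}). By \cite[Prop.~1.5]{AFKKZ} applied to $Y^{(4)}$, finitely many members $H_1,\ldots,H_r$ of $\mathfrak F$ generate a group $G$ which is $4$-transitive on $Y$.

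Choose a number field $k$ over which $X$, these actions, the universal cover of $Y$, and all its deck transformations are defined. If $H_i=\GG_a$, let $\Gamma_i=\cO_k$. If $H_i=\SL_2$, let $\Gamma_i$ be generated by the elementary matrices over $\cO_k$. These pairs are admissible.

The group $\Pi$ is now constant, so $H^1(\cO/\fp,\Pi)$ is the set of conjugacy classes of $\pi_1(Y)$. Theorem~\ref{thm:SA} gives the first assertion of (a). By (SA) and Proposition~\ref{prop:alt}(a), the group induced by $\Gamma$ on an orbit contains the alternating group. It is generated by elements of order $p={\rm char}\,(\cO/\fp)$, and these are even permutations for $p>2$. This proves (a).

By Proposition~\ref{prop:alt}(b), the results of Section~\ref{sec:SA} apply to every $Y^{(m)}$. Now (b) follows from Theorem~\ref{thm:SA} and Corollary~\ref{cor:thin}, and (c) follows from Theorem~\ref{thm:exp}.
\end{proof}

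\subsection{The affine spaces}
Let $\SAff_n$ be the group of affine transformations of $\A^n$ with determinant $1$. For $n\ge2$ it is perfect and simply connected. On $\A^n$ one nonlinear generator suffices, and it can be chosen arbitrarily.

\begin{cor}
Let $n\ge2$, and let $\Gamma_0\subset\SAff_n(\QQ)$ be a Zariski dense subgroup with a finite symmetric generating set $\Sigma_0$. There is $\varepsilon>0$ such that for any non-affine $g\in\Aut(\A^n_\QQ)$ the group $\Gamma$ generated by $\Sigma=\Sigma_0\cup g\Sigma_0g^{-1}$ has the following properties. For almost all $p$ it induces the alternating group on $\FF_p^n$. For any $m$ and almost all $p$, the set of $m$-tuples of distinct points of $\FF_p^n$ is an $\varepsilon$-expander.
\end{cor}

\begin{proof}
If $g\SAff_ng^{-1}\subset\SAff_n$, then these groups coincide. So $g$ normalizes their unipotent radical, the group of translations, and is affine. Hence $G=\langle\SAff_n,\,g\SAff_ng^{-1}\rangle$ contains an element of $\SAut(\A^n)\setminus\SAff_n$. Any such element together with $\SAff_n$ generates an infinitely transitive group (\cite[Cor.~5.15]{AKZ}). One concludes as in the proof of Theorem~\ref{thm:main-3}.
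\end{proof}

For a suitable group, congruences determine the orbits themselves, and not only their closures.

\begin{thm}\label{thm:local-global}
Let $n\ge3$, and let $\Gamma$ be generated by $\SAff_n(\ZZ)$ and the map $(x_1+x_2^2,x_2,\ldots,x_n)$. Two $m$-tuples of distinct points of $\ZZ^n$ lie in the same $\Gamma$-orbit if and only if they do so modulo every positive integer.
\end{thm}

\begin{proof}
Only the ``if'' part needs a proof, and we may suppose that $m\ge2$. The following claim is an integral variant of Derksen's theorem on generators of the tame group.

\smallskip
\noindent{\bf Claim.} \emph{There is an integer $c\ge1$ such that $\Gamma$ contains all the maps $x_i\mapsto x_i+cf$, where $f$ is an integer polynomial of degree $<m$ in the remaining variables.}

\smallskip
\noindent\emph{Proof of the claim.} Let $E$ be the additive group of those $f\in\ZZ[x_2,\ldots,x_n]$ for which $x_1\mapsto x_1+f$ belongs to $\Gamma$. It is stable under $\SAff_{n-1}(\ZZ)$ and contains $x_3$ and $x_2^2$. If $ax_3^j\in E$, then the maps $x_2\mapsto x_2\pm ax_3^j$ belong to $\Gamma$. So $(x_2\pm ax_3^j)^2\in E$, and therefore $2a^2x_3^{2j}\in E$. Thus $E\otimes\QQ$ contains arbitrarily high powers of $x_3$. Taking differences of translates we get all powers of $x_3$, and then all powers of linear forms. These span $\QQ[x_2,\ldots,x_n]$. Conjugation by signed permutations gives the claim for every $i$.

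\smallskip
We write an $m$-tuple as a matrix with columns $u_1,\ldots,u_n\in\ZZ^m$. For a column $u$ let $\Delta(u)$ be the product of the pairwise differences of its entries. Given columns $u,u',\ldots$, let $L(u,u',\ldots)\subset\ZZ^m$ consist of the vectors $f(u,u',\ldots)$, where $f$ is an integer polynomial of degree $<m$. Lagrange interpolation gives $L(u)\supset\Delta(u)\ZZ^m$.

Let $(u_i)$ and $(u'_i)$ be equivalent modulo every integer. Acting by $\SL_n(\ZZ)$ we may assume that $\Delta(u_1)\Delta(u_n)\ne0$. Put $D=c\,(m^2)!\,|\Delta(u_1)\Delta(u_n)|$. By the claim we have the following rule.
\begin{itemize}
\item[$(*)$] If the group $L$ formed from some of the columns contains $D\ZZ^m$, then an element of $\Gamma$ adds any prescribed vector of $D^2\ZZ^m$ to any other column.
\end{itemize}
Moving the second tuple by $\Gamma$ we may assume that $u'_i\equiv u_i\pmod{D^2}$ for all $i$. Then $\Delta(u'_1)\neq0$, and it has the same valuation as $\Delta(u_1)$ at each prime dividing $D$.

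Let $p\nmid D$, so that $p>m^2$. The points of the first tuple are distinct modulo $p$, hence so are those of the second. Consider two rows which $u'_1$ does not separate modulo $p$. They are separated by $u'_2+\sum_{j\ge3}\lambda_ju'_j$ for all $\lambda\in\FF_p^{n-2}$ outside at most one affine hyperplane. There are fewer than $p$ pairs of rows, so one $\lambda$ works for all of them. Only the finitely many primes dividing $\Delta(u'_1)$ impose a condition. Hence we can choose $\lambda\in D^2\ZZ^{n-2}$ which works for all $p\nmid D$.

After this linear change the congruences modulo $D^2$ persist, and the columns $u'_1,u'_2$ separate all rows modulo every $p\nmid D$. Products of $m-1$ linear polynomials show that $L(u'_1,u'_2)\otimes\ZZ_p=\ZZ_p^m$ for these $p$. For $p\mid D$ one has $L(u'_1)\otimes\ZZ_p\supset D\ZZ_p^m$. So $L(u'_1,u'_2)\supset D\ZZ^m$, and by $(*)$ we can replace $u'_n$ by $u_n$. Since $L(u_n)\supset D\ZZ^m$, we can then replace each of the other $u'_i$ by $u_i$.
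\end{proof}

\subsection{Final remarks}
Theorem~\ref{thm:main-1} allows unipotent generators, but our proof of Theorem~\ref{thm:main-2} does not, since (E) fails for $\GG_a$. Some hypothesis is necessary here, as translations of $\A^1$ show. We are not able to prove the following statement.

\begin{conj}
\emph{Let $\Gamma$ be generated by finitely many unipotent automorphisms over $\QQ$, and suppose that $G$ is $2$-transitive on a simply connected orbit $Y$. Then there is $\varepsilon>0$ such that $Y(\FF_p)$ is an $\varepsilon$-expander for almost all $p$.}
\end{conj}

Theorem~\ref{thm:local-global} leads to the following question.

\begin{sit}{\bf Problem.}
\emph{For which simply connected flexible varieties can the group $\Gamma$ in Theorem~{\rm\ref{thm:main-3}} be chosen so that its orbits on tuples of integral points are determined by congruences? Is this possible for $\A^2$?}
\end{sit}

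\end{document}
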